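\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{ithm}{Theorem}
\renewcommand{\theithm}{\Alph{ithm}}
\newtheorem*{iprob*}{Problem}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand*{\ZZ}{\mathbf{Z}}
\newcommand*{\CC}{\mathbf{C}}
\newcommand*{\sA}{\mathcal{A}}
\newcommand*{\sB}{\mathcal{B}}
\newcommand*{\sD}{\mathcal{D}}
\newcommand*{\sN}{\mathcal{N}}
\newcommand*{\ot}{\otimes}
\newcommand*{\dd}{\mathrm{d}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}

\title[Multiply transitive algebras that are not dense]{Multiply transitive operator algebras\\ that are not dense}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
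For every $n$, we construct an algebra of operators on Hilbert space that is topologically $n$-fold transitive but not $(n+1)$-fold transitive. Thus Jacobson's density theorem has no topological analogue. The algebra can be spanned by a uniformly bounded representation of the free group on two generators.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Context}
Let $\sA$ be a unital algebra of bounded operators on an infinite-dimensional complex Banach space $X$. It is \textbf{$n$-fold transitive} if the set
\[
\big\{ (Ax^1,\ldots,Ax^n) : A\in\sA \big\}
\]
is dense in $X^n$ whenever $x^1,\ldots,x^n\in X$ are linearly independent. These conditions become stronger as $n$ grows. The first one says that $\sA$ has no closed invariant subspace besides $0$ and $X$. All of them together say that $\sA$ is dense among bounded operators for the strong operator topology.

If one asks for the above set to be all of $X^n$, the hierarchy stops at $n=2$; this is Jacobson's density theorem~\cite{Jacobson}. In the topological setting, $n=1$ already suffices for density under various additional assumptions. For instance, it suffices if $\sA$ contains a non-zero compact operator~\cite{Lomonosov} or, on Hilbert space, a maximal abelian self-adjoint algebra~\cite{Arveson}.

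In general it does not suffice, as is shown by the operators without invariant subspaces of Enflo~\cite{Enflo} and Read~\cite{Read84}. On Hilbert space, counter-examples were announced only in 2026: a transitive commutant~\cite{OpenAI}, and operators without invariant subspaces (see~\cite{Hilbert} and the references there). All these algebras fail to be dense for the same reason. They commute with a non-scalar operator, and its graph is invariant in $X^2$.

Two-fold transitivity removes that obstruction entirely, since it forces every closed densely defined operator commuting with $\sA$ to be scalar. This leaves the topological counterpart of Jacobson's theorem.

\begin{iprob*}
Is every $2$-fold transitive algebra dense? Failing that, is there some $n$ for which $n$-fold transitivity implies $(n+1)$-fold transitivity?
\end{iprob*}

The question goes back at least to Rickart's book~\cite[\S2.4]{Rickart}. See~\cite{Arveson} and~\cite[Chapters~8 and~10]{RR} for Hilbert spaces, and~\cite{Dixon} for Banach spaces. We answer both parts in the negative.

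\begin{ithm}\label{ithm:algebra}
For every $n\geq 1$, there is a unital algebra of operators on a separable infinite-dimensional Hilbert space which is $n$-fold transitive but not $(n+1)$-fold transitive.

It can be chosen to be an increasing union of full matrix algebras.
\end{ithm}

For $n\geq 2$ we know of no earlier example, on any Banach space. The case $n=2$ also gives a negative answer, on Hilbert space, to the problem of Fell and Doran~\cite{FD,Zelazko}, who ask whether a transitive algebra with scalar commutant must be dense.

\subsection{Induction along trees}
We recall Monod's construction~\cite{Monod} of inadmissible irreducible representations of the automorphism group of a regular tree. It parallels Soergel's example~\cite{Soergel} for $\mathbf{SL}(2,\mathbf{R})$, whose idea is attributed to Vogan. The scalar parameter of the principal series is replaced by an operator $\tau$ on a Banach space $W$, so that the group acts on $W$-valued functions on the boundary by
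\begin{equation}\label{eq:monod}
(g v)(\xi) = \tau^{B(g,\xi)}\, v(g^{-1}\xi),
\end{equation}
where $B$ is the Busemann cocycle. Invariant subspaces are then governed by the fibre $W$, into which one plants the desired pathology. Since $\tau$ commutes with~\eqref{eq:monod}, the result is never $2$-fold transitive.

The construction for Theorem~\ref{ithm:algebra} has a similar form: we induce over the boundary of a binary tree with one operator parameter for each level. What is planted in the fibre is not an operator, but a relation between $n+1$ vectors that cannot be detected with $n$ vectors. For Theorem~\ref{ithm:group}, we use Monod's idea and feed the resulting algebra into a second induction, this time on the tree of a free product. Call a group representation \textbf{$n$-fold irreducible} if its linear span is $n$-fold transitive.

\begin{ithm}\label{ithm:group}
Let $n\geq 1$ and $\epsilon>0$. The free group on two generators has a representation on a separable Hilbert space, by operators of norm at most $1+\epsilon$, which is $n$-fold irreducible but not $(n+1)$-fold irreducible.
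\end{ithm}

The bound is optimal: an irreducible unitary representation spans a dense algebra, by Schur's lemma and the bicommutant theorem.

\medskip
The proofs are self-contained and use no counter-example to the invariant subspace problem, but several ideas have precedents. Acting with a large operator on a finite-dimensional head while keeping the tail under control is Read's method~\cite{Read85}. Operators that pass between different fibres of a direct integral are, as we understand it, also the device behind~\cite{OpenAI}. Our linear algebra is a variation on the fact that the traceless matrices of size $n+1$ form an $n$-fold but not $(n+1)$-fold transitive \emph{linear space}; see~\cite{Azoff,DMR}. The representations in \S\ref{sec:free} are operator-valued versions of those of Pytlik and Szwarc~\cite{PS}, in the spirit of Bo\.zejko~\cite{Bozejko}.

\section{Proofs}
\subsection{Linear algebra}
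Fix $n\geq 1$, put $N=n+1$ and let $E=\CC^N$, with standard basis $e_1,\ldots,e_N$. We write $|\cdot|$ for the norm of a finite-dimensional Hilbert space. Tensor products carry their Hilbert norm and spaces of linear maps carry the Hilbert--Schmidt norm, also written $|\cdot|$. Operator norms are written $\|\cdot\|$. We identify a $k$-tuple of vectors with a linear map defined on $\CC^k$.

Consider the orthogonal sum
\[
V=\CC v_0\oplus\big(\End(E)\ot\End(E)\big),
\]
where $v_0$ is a unit vector. Define linear maps $\lambda\colon V\ot E\to E$ and $\kappa\colon V\ot E\to\End(E)\ot E$ by
\begin{align*}
\lambda(v_0\ot\xi)&=\xi, & \lambda(B\ot p\ot\xi)&=\tr(p)\,B\xi,\\
\kappa(v_0\ot\xi)&=0, & \kappa(B\ot p\ot\xi)&=B\ot p\xi.
\end{align*}
For any Hilbert space $H$, we keep the names $\lambda,\kappa$ for the maps $1\ot\lambda$ and $1\ot\kappa$ on $H\ot V\ot E$. Choose $b\geq1$ with $\|\lambda\|,\|\kappa\|\leq b$ and set
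\[
c=b+b^2\sqrt N.
\]

The next two lemmas contain the entire difference between $n$ and $n+1$. The first says that, as seen through $\lambda$, one can send $n$ independent vectors anywhere without $\kappa$ noticing.

\begin{lem}\label{lem:n}
Let $H,H'$ be finite-dimensional Hilbert spaces and $\delta>0$. Let $h\colon\CC^n\to H\ot E$ and $u\colon\CC^n\to H'\ot E$ be linear maps, with $|ht|\geq\delta|t|$ for all $t\in\CC^n$.

Then there is a linear map $r\colon H\to H'\ot V$ such that
\[
\lambda(r\ot1)h=u,\qquad \kappa(r\ot1)h=0,\qquad \|r\|\leq|u|/\delta.
\]
For fixed $u$, one can take $r$ to be a Borel function of $h$.
\end{lem}

\begin{proof}
The map $B=u(h^*h)^{-1}h^*\colon H\ot E\to H'\ot E$ satisfies $Bh=u$ and $|B|\leq|u|/\delta$. Choose orthonormal bases $(m_i)$ of $H$ and $(m'_k)$ of $H'$. Let $B_{ki}\in\End(E)$ be the corresponding blocks of $B$, and write $ht=\sum_i m_i\ot\xi_i t$ with $\xi_i\colon\CC^n\to E$.

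Since $n<N$, the orthogonal complement of the image of $\xi_i$ is non-zero. Let $p_i$ be the orthogonal projection onto that complement, divided by its rank. Then
\[
\tr(p_i)=1,\qquad p_i\xi_i=0,\qquad |p_i|\leq1.
\]
Define $rm_i=\sum_k m'_k\ot B_{ki}\ot p_i$. For $t\in\CC^n$ we find
\begin{align*}
\lambda(r\ot1)ht&=\sum_{i,k}m'_k\ot B_{ki}\xi_it=Bht=ut,\\
\kappa(r\ot1)ht&=\sum_{i,k}m'_k\ot B_{ki}\ot p_i\xi_it=0.
\end{align*}
Moreover $\|r\|\leq|r|\leq|B|$. All these formulas are Borel in $h$.
\end{proof}

For $m\in H$, let $\iota_m\colon E\to H\ot E$ be the map $\xi\mapsto m\ot\xi$. Given a linear map $z\colon E\to H\ot E$, put
\[
d(z)=\min_{m\in H}|z-\iota_m|.
\]
The second lemma says that $\kappa$ does notice when $\lambda$ moves an $N$-tuple away from the tuples $\iota_m$.

\begin{lem}\label{lem:N}
Let $H$ be a finite-dimensional Hilbert space. Every linear map $z\colon E\to(H\ot V)\ot E$ satisfies
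\[
d(\lambda z)\leq c\,\big(|\kappa z|+d(z)\big).
\]
\end{lem}

\begin{proof}
Choose $m\in H\ot V$ with $|z-\iota_m|=d(z)$. Write $m=m_0\ot v_0+m_1$, where $m_0\in H$ and $m_1\in H\ot\End(E)\ot\End(E)$. The map $\kappa\iota_m=\kappa\iota_{m_1}$ is just $m_1$, viewed as a linear map from $E$ to $H\ot\End(E)\ot E$. Hence
\[
|m_1|=|\kappa\iota_m|\leq|\kappa z|+b\,d(z).
\]
On the other hand, $\lambda z-\iota_{m_0}=\lambda(z-\iota_m)+\lambda\iota_{m_1}$ and $|\iota_{m_1}|=\sqrt N|m_1|$. Thus $d(\lambda z)\leq b\,d(z)+b\sqrt N|m_1|$, and the two estimates combine to give the statement.
\end{proof}

\subsection{The tree}
The vertices at level $j$ of the binary rooted tree form the set $\Omega_j=\{0,1\}^j$. We give it the uniform probability measure, and $\ell^2(\Omega_j)$ refers to that measure. The \textbf{boundary} of the tree is the space $\Omega$ of all binary sequences $\omega=(\omega_1,\omega_2,\ldots)$, with the uniform product measure.

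Starting from $\Theta_0=1$, define for $j\geq1$
\begin{equation}\label{eq:constants}
\theta_j=(2c)^{-j}\,\Theta_{j-1},\qquad \Theta_j=\theta_1\cdots\theta_j,\qquad K_j=(2c)^j/\Theta_j,
\end{equation}
and put $K_0=1$. The \textbf{weight} of level $l\geq0$ is the function
\[
w_l(\omega)=\theta_1^{\omega_1}\cdots\theta_l^{\omega_l}
\]
on $\Omega$. As $\theta_j\leq1/2$, we have
\begin{equation}\label{eq:weights}
\Theta_l\leq w_l\leq1,\qquad \int_\Omega w_l^2\leq(5/8)^l,\qquad K_lw_l\geq(2c)^l.
\end{equation}

\subsection{The representation}
Let $M_l=V^{\ot l}$, so that $M_0=\CC$. For $l\geq1$, the maps $\lambda$ and $\kappa$ are defined on $M_l\ot E=M_{l-1}\ot V\ot E$, where they involve only the last two factors. We set $\kappa=0$ on $M_0\ot E$.

Consider the sequences $x=(x_l)_{l\geq0}$ with
\[
x_l\in L^2(\Omega,M_l\ot E),\qquad \lambda x_{l+1}=x_l,
\]
for which the following norm is finite:
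\[
\|x\|^2=\sum_{l\geq0}\|x\|_l^2,\qquad
\|x\|_l^2=\int_\Omega w_l^2\,\big(|x_l|^2+K_l^2\,|\kappa x_l|^2\big).
\]
Each $\|\cdot\|_l$ is equivalent to the $L^2$-norm of $x_l$. The conditions $\lambda x_{l+1}=x_l$ are therefore closed, and these sequences form a separable Hilbert space.

Put $P_L=\ell^2(\Omega_L)\ot M_L$. An element of $P_L\ot E$ is a function $x_L\colon\Omega\to M_L\ot E$ that depends only on the first $L$ digits. We extend it to a sequence $x$ as follows. For $l<L$, let $x_l=\lambda^{L-l}x_L$. For $l>L$, let $x_l$ be obtained from $x_L$ by inserting $v_0^{\ot(l-L)}$ in front of the factor $E$. For $l>L$ we then have $\kappa x_l=0$ and $|x_l|=|x_L|$, so that $\|x\|$ is finite by~\eqref{eq:weights}.

We call such an $x$ \textbf{elementary of depth $L$}. It is then also elementary of any larger depth. Our Hilbert space $X$ is the closure of the space of elementary sequences. It is infinite-dimensional.

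\medskip
Let $\sA_j=\End(P_j)$. Up to the order of the factors, $P_{j+1}=P_j\ot\ell^2(\Omega_1)\ot V$. We embed $\sA_j$ into $\sA_{j+1}$ by $A\mapsto A\ot1$, and define
\[
\sA=\bigcup_{j\geq0}\sA_j.
\]
For $l\geq j$, the space $P_j$ is a tensor factor of $L^2(\Omega,M_l\ot E)$; it accounts for the first $j$ digits and the first $j$ copies of $V$. Hence $A\in\sA_j$ acts on that space. If $l>j$, this action commutes with $\lambda$ and $\kappa$. We can thus define a sequence $Ax$ by
\[
(Ax)_l=Ax_l\quad(l\geq j),\qquad (Ax)_l=\lambda^{j-l}Ax_j\quad(l<j).
\]
This rule is multiplicative in $A$ and compatible with the embeddings. On elementary sequences of depth $L\geq j$, it is the action of $A\ot1$ on $P_L\ot E$.

The operator $A$ is bounded. Indeed, for $l>j$ the weight $w_l$ is the product of $w_j\in[\Theta_j,1]$ and a function of the digits after the $j$th. Therefore
\[
\|Ax\|_l\leq\Theta_j^{-1}\,\|A\|_{\End(P_j)}\,\|x\|_l\qquad(l>j).
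\]
Each of the remaining terms $\|Ax\|_l$ with $l\leq j$ is at most a constant times $\|x\|_j$. We have obtained a unital representation of $\sA$ on $X$. It is faithful since each $\sA_j$ is simple, and we identify $\sA$ with its image.

\begin{rem}
Here is the relation with~\eqref{eq:monod}. The map sending $x$ to $\tilde x=(w_lx_l,\,w_lK_l\kappa x_l)_l$ embeds $X$ isometrically into $L^2(\Omega,W)$, where $W$ is a Hilbert sum indexed by the levels. Let $\tau_j$ be the operator on $W$ which is $\theta_j$ on the levels $l\geq j$ and the identity on the others. The tree automorphism $s_j$ that flips the $j$th digit defines an element of $\sA_j$, which acts by
\[
(s_j\tilde x)(\omega)=\tau_j^{\,2\omega_j-1}\,\tilde x(s_j\omega).
\]
Thus, moving from $\omega_j=0$ to $\omega_j=1$ shrinks the whole tail of a vector. This is what will pay for the large operators needed on its head.
\end{rem}

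A function $f\in L^\infty(\Omega)$ acts on sequences by $(fx)_l=fx_l$. If $f$ is locally constant, this operator belongs to $\sA$. Any $f\in L^\infty(\Omega)$ is the almost everywhere limit of a bounded sequence of locally constant functions $f_k$, and then $f_kx\to fx$ by dominated convergence. Consequently,
\begin{equation}\label{eq:Linfty}
\text{every closed $\sA$-invariant subspace of $X^n$ is $L^\infty(\Omega)$-invariant.}
\end{equation}
We use the notation $x_l$, $\|x\|_l$ and $\|x\|$ for tuples as well, with sums of squares over the entries.

\subsection{Transitivity}

\begin{prop}\label{prop:trans}
The algebra $\sA$ is $n$-fold transitive on $X$.
\end{prop}

\begin{proof}
Let $x\colon\CC^n\to X$ be injective and let $\sN\subseteq X^n$ be the closure of $\sA x$. Let $u$ be an $n$-tuple of elementary sequences, say of depth $L$. Such tuples are dense in $X^n$, so it suffices to show $u\in\sN$. For each $l\geq L$, we can view $u_l$ as a linear map $\CC^n\to P_l\ot E$. Its norm $U=|u_l|$ does not depend on $l$.

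\smallskip\noindent
\emph{The head of $x$.} The subspaces $\{t\in\CC^n:x_lt=0\text{ a.e.}\}$ decrease with $l$ and have trivial intersection. Hence one of them is trivial, say for $l=l_0$. The matrix-valued function $g(\omega)=x_{l_0}(\omega)^*x_{l_0}(\omega)$ is integrable, and there is $\delta>0$ with $\int g\geq2\delta^2$ as Hermitian matrices.

Let $j>\max(L,l_0)$. We write points of $\Omega$ as $\omega=(a,\omega_j,\omega')$, where $a\in\Omega_{j-1}$ and $\omega'=(\omega_{j+1},\omega_{j+2},\ldots)$. For each $l$, the function $a\mapsto x_l(a,0,\omega')$ is a linear map
\[
x_l^0(\omega')\colon\CC^n\longrightarrow\ell^2(\Omega_{j-1})\ot M_l\ot E.
\]
For $l=l_0$, its Gram matrix is
\[
g_j(\omega')=2^{1-j}\sum_{a\in\Omega_{j-1}}g(a,0,\omega').
\]
The operators $g\mapsto g_j$ have norm at most $2$ on $L^1(\Omega)$. They send a locally constant function to its integral once $j$ is large. By density, $g_j\to\int g$ in $L^1$. Therefore the measure of the set
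\[
S_j=\{\omega':g_j(\omega')\geq\delta^2\}
\]
tends to $1$. Since $x_{l_0}^0=\lambda^{j-l_0}x_j^0$ and $\|\lambda\|\leq c$, we have
\[
|x_j^0(\omega')t|\geq c^{-j}\delta\,|t|\qquad\text{for a.e. }\omega'\in S_j\text{ and all }t\in\CC^n.
\]

\smallskip\noindent
\emph{Moving the head.} We apply Lemma~\ref{lem:n} to $h=x_j^0(\omega')$ and to $u_{j-1}$, with
\[
H'=P_{j-1},\qquad H=\ell^2(\Omega_{j-1})\ot M_j=H'\ot V.
\]
This gives operators $r(\omega')\in\End(H)$, measurable in $\omega'\in S_j$, such that
\begin{equation}\label{eq:r}
\lambda\,r(\omega')x_j^0(\omega')=u_{j-1},\qquad
\kappa\,r(\omega')x_j^0(\omega')=0,\qquad
\|r(\omega')\|\leq c^jU/\delta.
\end{equation}
Put $r(\omega')=0$ outside $S_j$.

Let $\nu$ be the operator on functions of the $j$th digit given by $(\nu\phi)(1)=\phi(0)$ and $(\nu\phi)(0)=0$. Then $r(\omega')\ot\nu$ is a bounded measurable function of $\omega'$ with values in $\sA_j$. In a basis $(A_k)$ of $\sA_j$, it is a finite sum $\sum_kf_k(\omega')A_k$ with $f_k\in L^\infty$. By~\eqref{eq:Linfty}, the tuple
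\[
y^{(j)}=\sum_kf_kA_kx
\]
belongs to $\sN$. Write $y=y^{(j)}$ for the moment. For $l\geq j$ we have
\begin{equation}\label{eq:y}
y_l(\cdot,0,\omega')=0,\qquad y_l(\cdot,1,\omega')=r(\omega')\,x_l^0(\omega').
\end{equation}
Let $\chi_j$ be the indicator function of the set where $\omega_j=1$ and $\omega'\in S_j$. The first identity of~\eqref{eq:r} gives $y_{j-1}=\chi_ju_{j-1}$. Applying $\lambda$, we deduce
\begin{equation}\label{eq:head}
y_l=\chi_ju_l\qquad\text{for all }l<j.
\end{equation}

\smallskip\noindent
\emph{The tail.} Let $l\geq j$ and put $w'=\prod_{j<i\leq l}\theta_i^{\omega_i}$, which depends on $\omega'$ only. For all $a\in\Omega_{j-1}$,
\[
w_l(a,1,\omega')\leq\theta_j\,w',\qquad w_l(a,0,\omega')\geq\Theta_{j-1}\,w'.
\]
If $l>j$, then $r(\omega')$ commutes with $\kappa$. If $l=j$, then $\kappa y_j=0$ by~\eqref{eq:r}. In both cases, \eqref{eq:r} and~\eqref{eq:y} yield
\[
\|y\|_l^2\leq\theta_j^2\Big(\frac{c^jU}{\delta}\Big)^2\cdot\frac12\int w'^{\,2}\big(|x_l^0|^2+K_l^2|\kappa x_l^0|^2\big)\,\dd\omega'.
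\]
The part of $\|x\|_l^2$ coming from $\omega_j=0$ gives
\[
\|x\|_l^2\geq\Theta_{j-1}^2\cdot\frac12\int w'^{\,2}\big(|x_l^0|^2+K_l^2|\kappa x_l^0|^2\big)\,\dd\omega'.
\]
Since $\theta_jc^j/\Theta_{j-1}=2^{-j}$ by~\eqref{eq:constants}, we conclude that
\begin{equation}\label{eq:tail}
\|y\|_l\leq2^{-j}\,(U/\delta)\,\|x\|_l\qquad\text{for all }l\geq j.
\end{equation}

\smallskip\noindent
\emph{The limit.} Together, \eqref{eq:head} and~\eqref{eq:tail} give
\[
\|y^{(j)}-\chi_ju\|\leq2^{-j}(U/\delta)\|x\|+\Big(\sum_{l\geq j}\|u\|_l^2\Big)^{1/2},
\]
which tends to zero as $j\to\infty$. The functions $\omega\mapsto\omega_j$ converge weak-$*$ to $1/2$ in $L^\infty(\Omega)$. So do the $\chi_j$, because the measure of $S_j$ tends to $1$. For any $z\in X^n$, the functional $f\mapsto\langle fu,z\rangle$ on $L^\infty(\Omega)$ is given by an integrable function. Hence $\chi_ju$, and with it $y^{(j)}$, converges weakly to $u/2$. A closed subspace is weakly closed, so $u\in\sN$.
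\end{proof}

\subsection{An invariant relation}
The elementary sequences of depth zero form a copy of $E$ in $X$. In particular, $e=(e_1,\ldots,e_N)$ is a linearly independent $N$-tuple in $X$. Let $\sD\subseteq X^N$ be the closure of $\sA e$.

\begin{prop}\label{prop:relation}
The tuple $(e_1,0,\ldots,0)$ does not belong to $\sD$.
\end{prop}

\begin{proof}
We regard $z\in X^N$ as a linear map $E\to X$, so that $z_l(\omega)$ is a linear map $E\to M_l\ot E$. We claim that every $z\in\sD$ satisfies
\begin{equation}\label{eq:relation}
\int_\Omega d(z_0)^2\leq\sum_{l\geq1}\int_\Omega w_l^2K_l^2\,|\kappa z_l|^2.
\end{equation}
Each side is the square of a continuous seminorm on $X^N$. We can therefore assume $z=Ae$ with $A\in\sA_L$ for some $L$.

Since $A$ does not act on the factor $E$, there is $m\in P_L$ with $z_L(\omega)=\iota_{m(\omega)}$. In other words, $d(z_L(\omega))=0$ for all $\omega$. We now apply Lemma~\ref{lem:N} at the levels $L,L-1,\ldots,1$ and then use~\eqref{eq:weights}. This gives, pointwise on $\Omega$,
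\[
d(z_0)\leq\sum_{l=1}^Lc^l\,|\kappa z_l|\leq\sum_{l=1}^L2^{-l}\,w_lK_l\,|\kappa z_l|.
\]
The Cauchy--Schwarz inequality now implies~\eqref{eq:relation}.

For $z=(e_1,0,\ldots,0)$, the right-hand side of~\eqref{eq:relation} vanishes. The left-hand side does not: $z_0$ is a constant matrix of rank one, and $d(z_0)$ is its distance to the scalar matrices of size $N\geq2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ithm:algebra}]
The algebra $\sA$ is the increasing union of the full matrix algebras $\sA_j$. It is $n$-fold transitive by Proposition~\ref{prop:trans}. By Proposition~\ref{prop:relation}, the orbit of the independent $(n+1)$-tuple $e$ is not dense.
\end{proof}

\subsection{The free group}\label{sec:free}
Let $G_0$ be the free product of the groups $\{1,\sigma_i\}$ of order two, for $i\in\ZZ$. Its Cayley graph is a tree. We attach to each generator $\sigma_i$ an operator $\alpha_i\in\sA$, to be specified later, with $\|\alpha_i\|\leq\eta$ for some fixed $0<\eta<1$. Define $\pi(\sigma_i)$ on $\ell^2(G_0,X)$ by
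\begin{align*}
\pi(\sigma_i)(\delta_1\ot v)&=\delta_1\ot\alpha_iv+\delta_{\sigma_i}\ot v,\\
\pi(\sigma_i)(\delta_{\sigma_i}\ot v)&=\delta_1\ot(1-\alpha_i^2)v-\delta_{\sigma_i}\ot\alpha_iv,\\
\pi(\sigma_i)(\delta_\gamma\ot v)&=\delta_{\sigma_i\gamma}\ot v\qquad(\gamma\neq1,\sigma_i).
\end{align*}
These operators are involutions, so they define a representation $\pi$ of $G_0$.

Let $g=g_1\cdots g_k$ be a reduced word in the generators, and let $\beta_m$ be the operator attached to $g_m$. For $0\leq i\leq k$, put $a_i=g_1\cdots g_i$ and $b_i=g^{-1}a_i=g_k\cdots g_{i+1}$.

\begin{lem}\label{lem:matrix}
If $\gamma\notin\{b_0,\ldots,b_k\}$, then $\pi(g)(\delta_\gamma\ot v)=\delta_{g\gamma}\ot v$. Furthermore,
\begin{align}
\pi(g)(\delta_{b_k}\ot v)&=\sum_{m\leq k}\delta_{a_m}\ot\beta_{m+1}\cdots\beta_k\,v,\label{eq:column}\\
\pi(g)(\delta_{b_i}\ot v)&=\sum_{m\leq i}\delta_{a_m}\ot\beta_{m+1}\cdots\beta_i(1-\beta_{i+1}^2)v\;-\;\delta_{a_{i+1}}\ot\beta_{i+1}v\label{eq:others}
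\end{align}
for $i<k$. In particular,
\[
\|\pi(g)\|\leq\eta+\frac{1+\eta^2}{1-\eta}.
\]
\end{lem}

\begin{proof}
The word $g_{i+1}\cdots g_k\gamma$ equals $1$ or $g_i$ only if $\gamma$ equals $b_i$ or $b_{i-1}$. This proves the first assertion. Applied to $a_{i-1}$ in place of $g$, that assertion gives $\pi(a_{i-1})(\delta_{g_i}\ot v)=\delta_{a_i}\ot v$. Hence
\[
\pi(a_i)(\delta_1\ot v)=\pi(a_{i-1})(\delta_1\ot\beta_iv)+\delta_{a_i}\ot v.
\]
As $b_k=1$, formula~\eqref{eq:column} follows by induction.

Now let $i<k$. The last $k-i-1$ letters of $g$ move $\delta_{b_i}\ot v$ to $\delta_{g_{i+1}}\ot v$. The letter $g_{i+1}$ turns this into $\delta_1\ot(1-\beta_{i+1}^2)v-\delta_{g_{i+1}}\ot\beta_{i+1}v$. Applying $\pi(a_i)$ gives~\eqref{eq:others}.

Thus $\pi(g)$ is the direct sum of an isometry and of a finite operator matrix with rows $a_m$ and columns $b_i$. On the diagonal $i-m=s\geq0$, the entries have norm at most $\eta^s(1+\eta^2)$. On the diagonal $i-m=-1$, they have norm at most $\eta$. All other entries vanish, and summing over the diagonals gives the bound.
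\end{proof}

\begin{proof}[Proof of Theorem~\ref{ithm:group}]
Choose $\eta$ so small that the bound of Lemma~\ref{lem:matrix} is at most $1+\epsilon$. Since $\sA$ has countable dimension, it is spanned by a sequence $(T_m)_{m\geq0}$ with $\|T_m\|\leq\eta$ in which every term occurs infinitely often. Put $\alpha_{2^m}=T_m$, and put $\alpha_i=0$ if $i$ is not a power of two.

Let $G=G_0\rtimes\langle\zeta\rangle$, where $\zeta$ has infinite order and $\zeta\sigma_i\zeta^{-1}=\sigma_{i+1}$. This group is generated by $\sigma_0$ and $\zeta$. It therefore suffices to find the desired representation for $G$. We let $G$ act on the square-summable functions $f\colon\ZZ\to\ell^2(G_0,X)$ by
\[
(\Pi(\zeta)f)(k)=f(k-1),\qquad(\Pi(\sigma_i)f)(k)=\pi(\sigma_{i-k})f(k).
\]
By Lemma~\ref{lem:matrix}, $\|\Pi(g)\|\leq1+\epsilon$ for all $g\in G$.

The underlying space is $\ell^2(J,X)$ with $J=\ZZ\times G_0$. We write $o=(0,1)\in J$ and denote the matrix units by $E_{p,q}$ for $p,q\in J$. Every $\Pi(g)$ is a matrix with entries in $\sA$ and with finitely many non-zero entries in each column. Hence $\ell^2(J,\sD)$ is a closed invariant subspace of $\ell^2(J,X)^N$. It contains the independent tuple $\delta_o\ot e$, and it is proper by Proposition~\ref{prop:relation}. Thus $\Pi$ is not $(n+1)$-fold irreducible.

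\smallskip
Let $\sB$ be the closure of the span of $\Pi(G)$ in the weak operator topology. It is an algebra, and it preserves every closed $\Pi(G)$-invariant subspace of $\ell^2(J,X)^n$. We claim that $\sB$ contains $E_{o,o}\ot\sA$ and all $E_{p,q}\ot1$.

Fix $\gamma,\gamma'\in G_0$. If $\sigma_i$ occurs in neither of these words, then the $(\gamma',\gamma)$-entry of $\pi(\sigma_i)$ is $\alpha_i$ when $\gamma=\gamma'=1$, and is zero otherwise. Moreover, for fixed $k\neq0$ we have $\alpha_{2^m-k}=0$ when $m$ is large. Now let $m\to\infty$ along the indices for which $T_m$ equals a given $T$. The bounded sequence $\Pi(\sigma_{2^m})$ then converges weakly to $E_{o,o}\ot T$. Hence $\sB$ contains $E_{o,o}\ot A$ for every $A$ in the norm closure of $\sA$, and in particular for $A=1$.

Next, let $g\in G_0$ be non-trivial. By~\eqref{eq:column} and~\eqref{eq:others},
\begin{align*}
\Pi(g)(E_{o,o}\ot1)&=E_{(0,g),o}\ot1+\cdots,\\
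(E_{o,o}\ot1)\Pi(g)&=E_{o,(0,g^{-1})}\ot(1-\beta_1^2)+\cdots,
\end{align*}
where the dots stand for similar terms with shorter words and with coefficients in $\sA$. The operator $1-\beta_1^2$ is invertible in the norm closure of $\sA$. By induction on word length, $\sB$ contains $E_{(0,g),o}\ot1$ and $E_{o,(0,g)}\ot1$ for all $g\in G_0$. Products of these with each other and with powers of $\Pi(\zeta)$ give all matrix units. This proves the claim.

\smallskip
Finally, let $x\colon\CC^n\to\ell^2(J,X)$ be injective and let $\sN$ be the closed invariant subspace of $\ell^2(J,X)^n$ that it generates. By the claim, $\sN=\ell^2(J,\sN_0)$ for a closed $\sA$-invariant subspace $\sN_0\subseteq X^n$. This subspace contains each coordinate $x(p)\colon\CC^n\to X$.

The algebra $\sA$ is $k$-fold transitive for all $k\leq n$. Taking for $k$ the rank of $x(p)$, we see that $\sN_0$ contains every linear map $\CC^n\to X$ that vanishes on $\ker x(p)$. These kernels have trivial intersection, so their annihilators span the dual of $\CC^n$. It follows that $\sN_0=X^n$, and hence $\Pi$ is $n$-fold irreducible.
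\end{proof}

The algebra $\sA$ itself is also spanned by a group, namely the direct sum of countably many copies of any finite group acting irreducibly on $\ell^2(\Omega_1)\ot V$. That representation cannot be uniformly bounded, because uniformly bounded representations of amenable groups on Hilbert space are similar to unitary ones.

\begin{thebibliography}{99}

\bibitem{Arveson}
W.~B. Arveson, \emph{A density theorem for operator algebras}, Duke Math. J. \textbf{34} (1967), 635--647.

\bibitem{Azoff}
E.~A. Azoff, \emph{On finite rank operators and preannihilators}, Mem. Amer. Math. Soc. \textbf{64} (1986), no.~357.

\bibitem{Bozejko}
M.~Bo\.zejko, \emph{Uniformly bounded representations of free groups}, J. Reine Angew. Math. \textbf{377} (1987), 170--186.

\bibitem{DMR}
K.~R. Davidson, L.~W. Marcoux and H.~Radjavi, \emph{Transitive spaces of operators}, Integral Equations Operator Theory \textbf{61} (2008), 187--210.

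\bibitem{Dixon}
P.~G. Dixon, \emph{Topologically irreducible representations and radicals in Banach algebras}, Proc. London Math. Soc. (3) \textbf{74} (1997), 174--200.

\bibitem{Enflo}
P.~Enflo, \emph{On the invariant subspace problem for Banach spaces}, Acta Math. \textbf{158} (1987), 213--313.

\bibitem{FD}
J.~M.~G. Fell and R.~S. Doran, \emph{Representations of $*$-algebras, locally compact groups, and Banach $*$-algebraic bundles}, vol.~1, Academic Press, 1988.

\bibitem{Jacobson}
N.~Jacobson, \emph{Structure theory of simple rings without finiteness assumptions}, Trans. Amer. Math. Soc. \textbf{57} (1945), 228--245.

\bibitem{Lomonosov}
V.~I. Lomonosov, \emph{Invariant subspaces for the family of operators which commute with a completely continuous operator}, Funct. Anal. Appl. \textbf{7} (1973), 213--214.

\bibitem{Monod}
N.~Monod, \emph{Inadmissible representations of the tree automorphism group}, preprint (2026), arXiv:2603.16819.

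\bibitem{OpenAI}
OpenAI, \emph{Backward intertwiners and a transitive commutant}, preprint (2026), github.com/openai/math.

\bibitem{PS}
T.~Pytlik and R.~Szwarc, \emph{An analytic family of uniformly bounded representations of free groups}, Acta Math. \textbf{157} (1986), 287--309.

\bibitem{Hilbert}
\emph{Quasinilpotent and quasidiagonal operators without invariant subspaces on real and complex Hilbert spaces}, preprint (2026), arXiv:2612.11974.

\bibitem{RR}
H.~Radjavi and P.~Rosenthal, \emph{Invariant subspaces}, Springer, 1973.

\bibitem{Read84}
C.~J. Read, \emph{A solution to the invariant subspace problem}, Bull. London Math. Soc. \textbf{16} (1984), 337--401.

\bibitem{Read85}
C.~J. Read, \emph{A solution to the invariant subspace problem on the space $l_1$}, Bull. London Math. Soc. \textbf{17} (1985), 305--317.

\bibitem{Rickart}
C.~E. Rickart, \emph{General theory of Banach algebras}, Van Nostrand, 1960.

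\bibitem{Soergel}
W.~Soergel, \emph{An irreducible not admissible Banach representation of $\mathrm{SL}(2,\mathbf{R})$}, Proc. Amer. Math. Soc. \textbf{104} (1988), 1322--1324.

\bibitem{Zelazko}
W.~\.Zelazko, \emph{On a problem of Fell and Doran}, Colloq. Math. \textbf{62} (1991), 31--37.

\end{thebibliography}

\end{document}
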